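\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newcounter{lemma}\newcounter{theorem}\newcounter{property}
\newcounter{corol}\newcounter{remark}\newcounter{example}\newcounter{defin}
\newenvironment{lemma}{\par\medskip\refstepcounter{lemma}\textbf{Lemma \thelemma.} \itshape}{\par\medskip}
\newenvironment{theorem}{\par\medskip\refstepcounter{theorem}\textbf{Theorem \thetheorem.} \itshape}{\par\medskip}
\newenvironment{property}{\par\medskip\refstepcounter{property}\textbf{Proposition \theproperty.} \itshape}{\par\medskip}
\newenvironment{corollary}{\par\medskip\refstepcounter{corol}\textbf{Corollary \thecorol.} \itshape}{\par\medskip}
\newenvironment{definition}{\par\medskip\refstepcounter{defin}\textbf{Definition \thedefin.} \itshape}{\par\medskip}
\newenvironment{remark}{\par\medskip\refstepcounter{remark}\textbf{Remark \theremark.} }{\par\medskip}
\newenvironment{example}{\par\medskip\refstepcounter{example}\textbf{Example \theexample.} }{\par\medskip}

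\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathsf{E}\,}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\St}{\mathfrak{S}}
\newcommand{\qed}{{\hfill $\Box$}\medskip}

\begin{document}
\title{Dimension-free monogamy of quantum correlations\\ and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Correlations shared symmetrically by many quantum systems are nearly
classical. For infinitely many systems this is the quantum de Finetti
theorem \cite{St,HM}, which represents a symmetric state as the
barycenter of a measure on product states. Its finite versions
require the number of systems to be large compared with the dimension
\cite{CKMR}, with the logarithm of the dimension \cite{BCY}, or with
the number of available measurements \cite{TDS}. They give no
information when a fixed number of systems of unlimited dimension can
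be measured in an unlimited number of ways.

This is precisely the situation in games with entangled players.
Kempe, Kobayashi, Matsumoto, Toner and Vidick \cite{KKMTV} proposed
to protect a two-player game against entanglement by adding a third
player, who must repeat the answer of one of the other two. They
proved that this works, with a loss in soundness that is polynomial
in the number of questions (see also \cite{IKPSY}). Can the loss be
made constant? Constant soundness was later obtained for special
games built on algebraic tests, by Ito and Vidick \cite{IV} and in
subsequent work (see \cite{V} with its erratum, and \cite{JNVWY}).
These arguments do not apply to an arbitrary game.

Brand\~ao and Harrow \cite{BH} approached the same problem through de
Finetti theorems. They showed that a $k$-extendible state is within
$\sqrt{2\ln d/k}$ of a separable one when the first party applies a
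random channel with $d$-dimensional output and the second party makes
a measurement chosen independently of it. They conjectured that a
single separable state serves for all such channels and measurements.
As far as we know, no bound depending only on $d$ and $k$ and tending
to zero as $k\to\infty$ has been proved, even for $d=2$.

In this paper we solve the first problem completely. For every game
the third player reduces the entangled case to the classical one with
the loss of a factor at most~$11$ (Theorem~\ref{games}). We also
prove the estimate conjectured by Brand\~ao and Harrow up to a
constant factor for each fixed $d$, and up to logarithmic factors in
general (Theorem~\ref{ext}). Its exact form remains open. Both
results come from one inequality. If three systems are in a symmetric
state, then the state of each is the barycenter of a measure in which
the mean variance of \emph{every} observable is bounded by a constant
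times the disagreement between two copies of that observable
(Theorem~\ref{main}).

Protasov and Shirokov \cite{PS}
study convex hulls of functions through the sets of measures with a
given barycenter. These sets remain compact for the noncompact set of
quantum states, a property they call $\mu$-compactness. We show that
a symmetric state of three systems defines a transformation of such a
set of measures, and we iterate it. The $\mu$-compactness allows us
to pass to the limit in the
dimension. The transformation is built from the transpose map of
Accardi--Cecchini and Petz \cite{AC,Petz} and the pretty good
measurement \cite{HW}. Its analysis adapts the second moment method
of Kesten and Stigum for broadcasting on trees \cite{KS,EKPS}. Trees
of quantum channels were used to model the emergence of classical
behavior in \cite{FC}.

The plan of the paper is the following. The main inequality is proved
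in Section~2, where we also give examples showing its limits.
Section~3 contains two de Finetti theorems that hold in infinite
dimensions. Games are considered in Section~4, and the remaining
problems in Section~5. Two matrix lemmas are placed in the Appendix.

\section{On exchangeable states of three systems}

\subsection{Definitions and basic properties}

All Hilbert spaces are complex and separable. An \emph{observable} is
a bounded Hermitian operator. A \emph{measurement} is a finite family
of positive operators with sum $I$. Our notation is as follows:
\begin{description}
\item[$\St(\HH)$] is the set of density operators in $\HH$ with the
trace norm metric;
\item[$\rho(a)$ \textmd{and} $V_\rho(a)$] are the mean $\Tr\rho a$
and the variance $\rho(a^2)-\rho(a)^2$;
\item[$M_x(\mathcal A)$] is the set of Borel probability measures on
a convex set $\mathcal A$ with barycenter~$x$;
\item[$\overline{\mathrm{co}}f$] is the largest convex lower
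semicontinuous minorant of a function $f$;
\item[$\|\cdot\|,\ \|\cdot\|_1,\ \|\cdot\|_2$] are the operator,
trace and Hilbert--Schmidt norms.
\end{description}

We need the following consequences of $\mu$-compactness
\cite[Propositions 4, 6 and 11]{PS}. For $\St(\HH)$ the first of them
goes back to \cite{HS}.

\begin{property}\label{mu}
Let $\mathcal A$ be $\St(\HH)$ or $\St(\HH)\times\St(\mathcal K)$.

\textup{1)} If $\mu_n\in M_{x_n}(\mathcal A)$ and $x_n\to x$, then a
subsequence of $\{\mu_n\}$ converges weakly to a measure in
$M_x(\mathcal A)$.

\textup{2)} If $f$ is continuous and bounded on $\mathcal A$, then
$\overline{\mathrm{co}}f(x)=\min_{\mu\in M_x(\mathcal A)}\int f\,d\mu$.
\end{property}

Let $P_n$ be the projector onto the span of the first $n$ vectors of
an orthonormal basis $\{e_i\}$. The \emph{truncation channels}
$$
\Pi_n(\rho)=P_n\rho P_n+\rho(I-P_n)\,|e_1\rangle\langle e_1|,
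$$
where $\rho(I-P_n)$ is a number, have finite dimensional outputs.
They and their tensor products converge to the identity at every
state.

\begin{definition}
A state $\omega\in\St(\HH^{\otimes n})$, $n\ge2$, is called
exchangeable if it is invariant under permutations of the factors.
If $\rho$ and $\omega_2$ are its marginals on one and on two factors,
the disagreement of an observable $a$ is
$$
\delta_\omega(a)=\tfrac12\,\omega_2\bigl((a\otimes I-I\otimes a)^2\bigr)
=\rho(a^2)-\omega_2(a\otimes a).
$$
\end{definition}

For a mixture $\omega=\int\sigma^{\otimes n}\mu(d\sigma)$ we have
\begin{equation}\label{iid}
\delta_\omega(a)=\int V_\sigma(a)\,\mu(d\sigma).
\end{equation}

\subsection{The main inequality}

One half of relation (\ref{iid}) holds, up to a constant, for every
exchangeable state of three systems.

\begin{theorem}\label{main}
Let $\omega\in\St(\HH^{\otimes3})$ be an exchangeable state with
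marginal $\rho$. There is a measure $\mu\in M_\rho(\St(\HH))$ such
that for all observables $a$
\begin{equation}\label{main-ineq}
\int V_\sigma(a)\,\mu(d\sigma)\ \le\ (2+\sqrt2)\,\delta_\omega(a).
\end{equation}
\end{theorem}

We begin with the case where $\dim\HH<\infty$ and $\rho$ is
invertible. Equip the real space of observables with the scalar
product
$$
\langle a,b\rangle=\Tr\rho^{1/2}a\rho^{1/2}b .
$$
The Cauchy--Schwarz inequality gives $\langle a,a\rangle\le\rho(a^2)$.
For an observable $X$ in $\HH\otimes\HH$ put
$$
\Lambda(X)=\rho^{-1/2}\,\mathrm{Tr}_{23}\bigl[\omega\,(I\otimes X)\bigr]\,\rho^{-1/2}.
$$
The map $\Lambda$ is positive and unital, and
\begin{equation}\label{Lambda}
\langle a,\Lambda(X)\rangle=\omega(a\otimes X),\qquad
\rho(\Lambda(X))=\omega_2(X).
\end{equation}
Let $Tb=\Lambda(b\otimes I)=\Lambda(I\otimes b)$. Then
$\langle a,Tb\rangle=\omega_2(a\otimes b)$, so the operator $T$ is
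self-adjoint. Being a positive unital map, it does not increase the
operator norm of an observable. Hence its eigenvalues lie in
$[-1,1]$. Define
$$
\gamma(\lambda)=\begin{cases}2\lambda-1/\lambda,&\lambda>1/\sqrt2,\\
0,&\lambda\le1/\sqrt2.\end{cases}
$$

\begin{lemma}\label{key}
If $\dim\HH<\infty$ and $\rho$ is invertible, there is a finitely
supported measure $\mu\in M_\rho(\St(\HH))$ such that for all
observables $a$
$$
\int\sigma(a)^2\,\mu(d\sigma)\ \ge\ \langle a,\gamma(T)a\rangle .
$$
\end{lemma}

\noindent{\tt Proof.} Let $\mathcal L$ be the span of the
eigenvectors of $T$ with eigenvalues greater than $1/\sqrt2$, and let
$T^{-1}$ denote the inverse of $T$ on $\mathcal L$. By an
\emph{estimator} we mean a measurement $\{E_z\}$ together with real
linear functionals $h_z$ on $\mathcal L$ such that
\begin{equation}\label{unbiased}
\sum_z h_z(x)E_z=x,\qquad x\in\mathcal L.
\end{equation}
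Its \emph{second moment} is the self-adjoint operator $Q$ on
$\mathcal L$ defined by
$$
\langle x,Qx\rangle=\sum_z\rho(E_z)\,h_z(x)^2 .
$$
Estimators exist: it suffices to take a measurement whose elements
span the space of observables.

Given an estimator, we construct a new one whose outcomes are pairs:
$$
E'_{zw}=\Lambda(E_z\otimes E_w),\qquad
h'_{zw}(x)=\tfrac12\bigl(h_z(y)+h_w(y)\bigr),\quad\text{where } y=T^{-1}x .
$$
The operators $E'_{zw}$ form a measurement because $\Lambda$ is
positive and unital. Condition (\ref{unbiased}) holds, since
$$
\sum_{z,w}h'_{zw}(x)E'_{zw}=\tfrac12\bigl(\Lambda(y\otimes I)+\Lambda(I\otimes y)\bigr)=Ty=x .
$$
By (\ref{Lambda}) and (\ref{unbiased}) the new second moment
satisfies
$$
\langle x,Q'x\rangle=\tfrac14\sum_{z,w}\omega_2(E_z\otimes E_w)\bigl(h_z(y)+h_w(y)\bigr)^2
=\tfrac12\langle y,Qy\rangle+\tfrac12\,\omega_2(y\otimes y).
$$
Thus
$$
Q'=\tfrac12\,T^{-1}QT^{-1}+\tfrac12\,T^{-1}.
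$$
The norm of $T^{-1}$ on the Euclidean space $\mathcal L$ is less than
$\sqrt2$, so this affine map is a strict contraction. Its fixed point
is $Q_\infty=T(2T^2-1)^{-1}$, the inverse of $\gamma(T)$ on
$\mathcal L$. Therefore the second moments $Q_t$ of the successive
estimators converge to $Q_\infty$, however large $Q_0$ may be.

To the estimator $\{E_z,h_z\}$ obtained after $t$ steps assign the
measure $\mu_t$ with atoms $\sigma_z$ and weights $p_z$ given by
$p_z\sigma_z=\rho^{1/2}E_z\rho^{1/2}$, omitting zero terms. It has
barycenter $\rho$, and $p_z=\rho(E_z)$. For an observable $a$ and
$x\in\mathcal L$ condition (\ref{unbiased}) gives
$\sum_zp_z\sigma_z(a)h_z(x)=\langle a,x\rangle$. Expanding the
inequality $\sum_zp_z(\sigma_z(a)-h_z(x))^2\ge0$ we get
$$
\int\sigma(a)^2\mu_t(d\sigma)\ \ge\ 2\langle a,x\rangle-\langle x,Q_tx\rangle .
$$
Take $x=\gamma(T)a\in\mathcal L$. Then the right-hand side tends to
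$\langle a,\gamma(T)a\rangle$. The measures $\mu_t$ do not depend on
$a$, so any limit point $\mu\in M_\rho(\St(\HH))$ of this sequence
satisfies the required inequality for all $a$. The inequality and the
barycenter depend only on $\int\sigma\otimes\sigma\,\mu(d\sigma)$.
By Carath\'eodory's theorem $\mu$ can therefore be replaced by a
finitely supported measure. \qed

\noindent{\tt The proof of Theorem~\ref{main}.} For
$\lambda\in[-1,1]$ we have
\begin{equation}\label{scalar}
1-\gamma(\lambda)\le(2+\sqrt2)(1-\lambda),\qquad
1-\lambda^2\gamma(\lambda)\le5(1-\lambda).
\end{equation}
Indeed, for $\lambda>1/\sqrt2$ the left-hand sides equal
$(1-\lambda)(2+1/\lambda)$ and $(1-\lambda)(1+2\lambda+2\lambda^2)$.
For other $\lambda$ they equal $1$, while
$(2+\sqrt2)(1-\lambda)\ge1$. Hence in the setting of Lemma~\ref{key}
\begin{align*}
\int V_\sigma(a)\,\mu(d\sigma)
&\le\bigl[\rho(a^2)-\langle a,a\rangle\bigr]+\langle a,(1-\gamma(T))a\rangle\\
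&\le(2+\sqrt2)\bigl[\rho(a^2)-\langle a,Ta\rangle\bigr],
\end{align*}
which is (\ref{main-ineq}).

Suppose next that $\rho$ has finite rank, and let $P$ be its support
projector. Construct $\mu$ in the space $P\HH$. Replacing $PaP$ by
$a$ increases both $\int V_\sigma\,d\mu$ and $\delta_\omega$ by the
same nonnegative number $\rho(a(I-P)a)$. So (\ref{main-ineq}) holds
for all observables in $\HH$.

In the general case let $\mu_n$ be the measure obtained for the state
$\omega^{(n)}=\Pi_n^{\otimes3}(\omega)$. Its barycenter $\Pi_n(\rho)$
tends to $\rho$. By Proposition~\ref{mu} a subsequence converges to
some $\mu\in M_\rho(\St(\HH))$. For each $a$ the function
$\sigma\mapsto V_\sigma(a)$ is continuous and bounded, and
$\delta_{\omega^{(n)}}(a)\to\delta_\omega(a)$. Thus
(\ref{main-ineq}) passes to the limit. \qed

Lower bounds for convex roofs by means of symmetric extensions were
used in \cite{TMG}. For sums of variances three copies already
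determine the roof up to a constant.

\begin{corollary}
Let $f(\sigma)=\sum_iV_\sigma(a_i)$, where $\sum_i\|a_i\|^2<\infty$.
Let $f_3(\rho)$ be the infimum of $\sum_i\delta_\omega(a_i)$ over
exchangeable states $\omega\in\St(\HH^{\otimes3})$ with marginal
$\rho$. Then
$$
f_3\ \le\ \overline{\mathrm{co}}f\ \le\ (2+\sqrt2)f_3 .
$$
\end{corollary}

\noindent{\tt Proof.} Combine the second part of Proposition~\ref{mu}
with (\ref{iid}) for the left inequality and with Theorem~\ref{main}
for the right one. \qed

In applications the decomposition has to be produced by measuring one
of the three systems. This changes only the constant.

\begin{property}\label{meas}
Let $\dim\HH<\infty$ and let $\omega\in\St(\HH^{\otimes3})$ be
exchangeable. There is a measurement of the third system, depending
only on $\omega$, whose outcome $Z$ has the following property. If an
arbitrary measurement $\{N_y\}$ is applied to each of the first two
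systems, with outcomes $Y$ and $Y'$, then for every function $f$ with
values in a Euclidean space
\begin{equation}\label{var}
\E\bigl|f(Y)-\E[f(Y)\,|\,Z]\bigr|^2\ \le\ \tfrac52\,\E|f(Y)-f(Y')|^2 .
\end{equation}
\end{property}

\noindent{\tt Proof.} Compressing all measurements to the support of
$\rho$, we may assume that $\rho$ is invertible. It suffices to treat
real $f$. Let $p_z$ and $\sigma_z$ be the weights and atoms of the
measure in Lemma~\ref{key}. Take the measurement
$E_z=p_z\rho^{-1/2}\sigma_z\rho^{-1/2}$; its outcome $z$ has
probability $p_z$. For $a=\sum_yf(y)N_y$ we have
$$
p_z\,\E[f(Y)\,|\,Z=z]=\omega_2(a\otimes E_z)=\langle Ta,E_z\rangle=p_z\,\sigma_z(Ta).
$$
By Lemma~\ref{key} applied to $Ta$, the left-hand side of (\ref{var})
does not exceed
$$
\bigl[\E f(Y)^2-\langle a,a\rangle\bigr]+\langle a,(1-T^2\gamma(T))a\rangle .
$$
The first term is nonnegative, because $\sum_yf(y)^2N_y\ge a^2$. By
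(\ref{scalar}) the sum is at most
$$
5\bigl[\E f(Y)^2-\langle a,Ta\rangle\bigr]
=5\bigl[\E f(Y)^2-\E f(Y)f(Y')\bigr],
$$
which is the right-hand side of (\ref{var}). \qed

\subsection{Examples}

In the first two examples $\sigma_1,\sigma_2,\sigma_3$ are the Pauli
matrices. The variances of any two of them add up to at least $1$ in
every state of a qubit.

\begin{example}
Two systems are not enough. The vector
$(|00\rangle+|11\rangle)/\sqrt2$ defines an exchangeable state with
$\delta_\omega(\sigma_1)=\delta_\omega(\sigma_3)=0$. So
(\ref{main-ineq}) fails for it with any constant.
\end{example}

\begin{example}\label{W}
For the vector $(|100\rangle+|010\rangle+|001\rangle)/\sqrt3$ we have
$\delta_\omega(\sigma_1)=\delta_\omega(\sigma_2)=1/3$. Hence the
constant in Theorem~\ref{main} cannot be less than $3/2$.
\end{example}

\begin{example}\label{anti}
The totally antisymmetric vector in $(\mathbb C^n)^{\otimes n}$
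defines an exchangeable state for which the flip of two factors has
mean $-1$. This mean is nonnegative in every separable state. Thus
$\omega_2$ is at trace norm distance at least $1$ from the separable
states for all $n$ (see \cite{CKMR}). A de Finetti theorem free of
the dimension must therefore use a weaker norm.
\end{example}

\section{The de Finetti properties of extendible states}

A state $\rho\in\St(\HH_A\otimes\HH_B)$ is \emph{separable} if it
lies in the closed convex hull of the product states. It is
\emph{$k$-extendible} if it is the marginal of a state of systems
$A,B_1,\dots,B_k$ that is invariant under permutations of
$B_1,\dots,B_k$. For a Hermitian trace class operator $X$ put
$$
\|X\|_{(d)}=\sup_{\Phi,\{N_y\}}\ \sum_y
\bigl\|\Phi\bigl(\mathrm{Tr}_B[X(I\otimes N_y)]\bigr)\bigr\|_1 ,
$$
where $\Phi$ runs over the channels from $A$ to a $d$-dimensional
system and $\{N_y\}$ over all measurements of $B$. This seminorm is
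at most $2$ on differences of states. The conjecture of \cite{BH}
says that in this seminorm every $k$-extendible state is within
$\sqrt{2\ln d/k}$ of a separable one.

\begin{theorem}\label{ext}
Let $d,k\ge2$ and let $\rho\in\St(\HH_A\otimes\HH_B)$ be
$k$-extendible. There is a separable state $\sigma$ with the same
marginals as $\rho$ such that
$$
\|\rho-\sigma\|_{(d)}\ \le\
\frac{\min\bigl\{\,8\sqrt d,\ 230\lceil\ln(dk)\rceil^2\,\bigr\}}{\sqrt k}.
$$
\end{theorem}

As in \cite{BH}, we obtain $\sigma$ by conditioning on measurements
of some of the systems $B_j$. The difference is that the measurements
supplied by Proposition~\ref{meas} are independent of $\Phi$ and
$\{N_y\}$. To reach the logarithmic bound we apply (\ref{var}) to
exponential functions, as is done when concentration is derived from
a Poincar\'e inequality \cite{GM,ABY}.
\medskip

\noindent{\tt Proof.} In parts 1)--4) both spaces are finite
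dimensional.

1) \emph{The construction.} Let $g,r$ be positive integers with
$(r+2)g\le k$. Choose disjoint blocks $G_0,\dots,G_{r+1}$ of $g$
systems $B_j$ each, with $B_1\in G_0$. We measure $G_1,\dots,G_r$ in
turn and denote by $Z_t$ the list of the first $t$ outcomes. Given
$Z_{t-1}$, the state is invariant under permutations of the systems
$B_j$ not yet measured. In particular, the state of the three blocks
$G_0,G_{r+1},G_t$ is exchangeable. In round $t$ we apply to $G_t$ the
measurement that Proposition~\ref{meas} assigns to this state. Put
\begin{equation}\label{sigma}
\sigma=\E\bigl[\rho_A^{Z_r}\otimes\rho_{B_1}^{Z_r}\bigr],
\end{equation}
where the factors are the conditional states given $Z_r$. This state
is separable and has the marginals of $\rho$.

Fix $\Phi$ and $\{N_y\}$. For suitable Hermitian $d\times d$ matrices
$W_y$ with $\|W_y\|\le1$, the sum in the definition of
$\|\rho-\sigma\|_{(d)}$ equals
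$$
\Delta=\sum_y\Tr(\rho-\sigma)\bigl(\Phi^*(W_y)\otimes N_y\bigr).
$$
Apply $\{N_y\}$ to every system of $G_0$ and $G_{r+1}$, obtaining
outcomes $Y=(Y_1,\dots,Y_g)$ and $Y'=(Y'_1,\dots,Y'_g)$. Let
$$
F=\frac1g\sum_{j=1}^gW_{Y_j},\qquad \bar F=\E[F\,|\,Z_r],
$$
and let $\tau$ be the image under $\Phi$ of the conditional state of
$A$ given $Z_r$ and $Y$. By the symmetry within $G_0$, the
contributions of $\rho$ and $\sigma$ to $\Delta$ are $\E\Tr\tau F$
and $\E\Tr\tau\bar F$. Hence
\begin{equation}\label{Delta}
\Delta\le\E\|F-\bar F\|.
\end{equation}

Let $S_j$ be the operator on functions of $(Y,Y',Z_{t-1})$ that
interchanges $Y_j$ and $Y'_j$. The $S_j$ are commuting self-adjoint
unitaries in $L^2$. On their joint eigenspaces one sees that
$(1-S_1\cdots S_g)^2\le\sum_j(1-S_j)^2$. Together with (\ref{var}),
applied conditionally on $Z_{t-1}$, this gives
\begin{equation}\label{round}
\E\bigl\|u-\E[u\,|\,Z_t]\bigr\|_2^2\ \le\ \frac52\sum_{j=1}^g\E\|u-S_ju\|_2^2
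\end{equation}
for every matrix function $u$ of $Y$ and $Z_{t-1}$.

2) \emph{The first bound.} For $k=2$ it is trivial, with $\sigma$ the
product of the marginals. Otherwise take $r=1$ and
$g=\lfloor k/3\rfloor\ge k/5$. Since $\|F-S_jF\|\le2/g$, relations
(\ref{Delta}) and (\ref{round}) yield
$$
\Delta^2\le\E\|F-\bar F\|_2^2\le10d/g\le50d/k .
$$

3) \emph{Successive localization.} Let $n,\ell$ be positive integers,
$g=810\cdot4^n$ and $r=2\ell n$, and assume that $(r+2)g\le k$.
Divide the rounds into $n$ stages of $2\ell$ rounds. We shall define
Hermitian matrices $C_0=0,C_1,\dots,C_n$, where $C_i$ depends only on
the outcomes of the first $i$ stages, such that the errors
$\varepsilon_i=\|F-C_i\|$ satisfy
\begin{equation}\label{stage}
\mathsf P\bigl\{2^{i-1}\varepsilon_{i-1}\le\ell,\ \ 2^i\varepsilon_i>\ell\bigr\}\ \le\ 5d\,e^{-\ell}.
\end{equation}

Suppose that $C_{i-1}$ is defined. Put $s=2^i$ and
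$$
w=\exp\bigl(-\max\{s\varepsilon_{i-1}-2\ell,\,0\}\bigr).
$$
For a random Hermitian matrix $C$ let
$$
\Theta(C)=\E\,w\,\Tr\bigl(e^{s(F-C)}+e^{-s(F-C)}\bigr).
$$
By the choice of $w$ we have $\Theta(C_{i-1})\le2d\,e^{2\ell}$.

Consider a round $t$ of stage $i$ and a matrix $C$ depending only on
$Z_{t-1}$. Put
$$
u=\sqrt w\,e^{s(F-C)/2},\qquad v=\sqrt w\,e^{-s(F-C)/2},
$$
so that $\Theta(C)=\E(\|u\|_2^2+\|v\|_2^2)$. The operator $S_j$
changes each of the matrices $\pm s(F-C)+(\ln w)I$ by at most $4s/g$
in norm. Lemma~\ref{exp} of the Appendix therefore gives
$$
\E\|u-S_ju\|_2^2\le4s^2g^{-2}\,\E\|u\|_2^2,
$$
and the same for $v$. By (\ref{round}),
$$
\E\bigl\|u-\E[u\,|\,Z_t]\bigr\|_2^2+\E\bigl\|v-\E[v\,|\,Z_t]\bigr\|_2^2
\ \le\ \frac{10s^2}{g}\,\Theta(C)\ \le\ \frac{\Theta(C)}{81}.
$$
Now apply Lemma~\ref{center} with $K=s(F-C)$, conditionally on each
value of $Z_t$, and put $C'=C-H/s$. The matrix $C'$ depends only on
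$Z_t$. Averaging and using the Cauchy--Schwarz inequality we obtain
$$
\Theta(C')\le2d+\tfrac13\,\Theta(C).
$$
Starting from $C_{i-1}$ and repeating this step $2\ell$ times, we
arrive at a matrix $C_i$ with
$\Theta(C_i)\le3d+2d\,(e/3)^{2\ell}\le5d$. In particular,
$\E w\,e^{s\varepsilon_i}\le5d$. Since $w=1$ whenever
$2^{i-1}\varepsilon_{i-1}\le\ell$, Markov's inequality proves
(\ref{stage}).

4) \emph{The second bound.} We have $\varepsilon_0\le1\le\ell$, so
(\ref{stage}) implies
$\mathsf P\{\varepsilon_n>\ell2^{-n}\}\le5dn\,e^{-\ell}$. Let $F^*$
be a copy of $F$ that is conditionally independent of it given $Z_r$.
Both matrices have norm at most $1$, and hence
$$
\Delta\le\E\|F-F^*\|\le2\,\E\min\{2,\varepsilon_n\}
\le2\ell\,2^{-n}+20dn\,e^{-\ell}.
$$
Take $\ell=\lceil\ln(dk)\rceil$. If $k<12960\,\ell^2$, then
$230\ell^2/\sqrt k>2$ and the product of the marginals will do.
Otherwise let $n\ge1$ be the largest integer with
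$3240\,\ell^24^n\le k$. Then $n\le\ell$, so
$(r+2)g\le4\ell^2g\le k$, as required. Moreover,
$2^{-n}<114\,\ell/\sqrt k$. Therefore
$$
\Delta\le228\,\ell^2/\sqrt k+20\,\ell/k\le230\,\ell^2/\sqrt k .
$$
In both 2) and 4) the state (\ref{sigma}) is independent of $\Phi$
and $\{N_y\}$. Choosing the better of the two constructions proves
the theorem in finite dimensions.

5) \emph{Infinite dimensions.} The states
$\rho_m=(\Pi_m\otimes\Pi_m)(\rho)$ are $k$-extendible and converge to
$\rho$. The corresponding states (\ref{sigma}) have the form
$\int\alpha\otimes\beta\,d\nu_m(\alpha,\beta)$, where $\nu_m$ is a
measure on $\St(\HH_A)\times\St(\HH_B)$ whose barycenter is the pair
of marginals of $\rho_m$. By Proposition~\ref{mu} a subsequence of
$\{\nu_m\}$ converges to a measure $\nu$ whose barycenter is the pair
of marginals of $\rho$. Put $\sigma=\int\alpha\otimes\beta\,d\nu$.
For fixed $\Phi$, $\{N_y\}$ and $\{W_y\}$ the function
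$\sum_y\alpha(\Phi^*(W_y))\,\beta(N_y)$ is continuous and bounded.
So the bound on $\Delta$ passes to the limit. \qed

When all the systems are exchangeable, pair correlations are
approximated at the faster rate $1/n$.

\begin{property}\label{pair}
Let $\omega\in\St(\HH^{\otimes n})$, $n\ge6$, be an exchangeable
state with marginal $\rho$. There is a measure
$\mu\in M_\rho(\St(\HH))$ such that for all observables $a,b$
$$
\Bigl|\,\omega_2(a\otimes b)-\int\sigma(a)\sigma(b)\,\mu(d\sigma)\Bigr|
\ \le\ \frac{10}{\lfloor n/3\rfloor-1}\sqrt{V_\rho(a)V_\rho(b)} .
$$
\end{property}

\noindent{\tt Proof.} Let first $\dim\HH<\infty$. Apply
Proposition~\ref{meas} to three blocks of $g=\lfloor n/3\rfloor$
systems. Let $\mu$ be the distribution of the conditional state,
given $Z$, of one system of the first block. Denote by $c(a,b)$ the
symmetric bilinear form under the modulus sign. Measure $a$ on every
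system of the first two blocks, and let $F,F'$ be the two arithmetic
means of the results. Then
$$
\E\bigl(F-\E[F\,|\,Z]\bigr)^2=\frac1g\int V_\sigma(a)\,\mu(d\sigma)+\frac{g-1}{g}\,c(a,a),
$$
while $\E(F-F')^2=2\delta_\omega(a)/g\le4V_\rho(a)/g$. Since
$0\le\int V_\sigma(a)\,d\mu\le V_\rho(a)$, inequality (\ref{var})
gives
$$
-V_\rho(a)\le(g-1)\,c(a,a)\le10\,V_\rho(a).
$$
The assertion follows by polarization. Compression of an observable
to a subspace containing the support of $\rho$ does not change $c$
and does not increase $V_\rho$. So the general case follows by
truncation and Proposition~\ref{mu}, as in Theorem~\ref{main}. \qed

\section{Applications to games with entangled players}

In a \emph{two-player game} $G$ a referee draws a pair of questions
$(x,y)$ from a given distribution on $\mathcal X\times\mathcal Y$,
sends one to each player, and accepts or rejects the pair of answers
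by a fixed rule. The sets of questions and answers are finite, and we
take $\mathcal X$ and $\mathcal Y$ disjoint. The \emph{classical
value} $v(G)$ is the maximal probability of acceptance when each
answer is a function of the question. Shared randomness does not
increase it. The \emph{entangled value} $v^*$ of a game with any
number of players is the supremum of this probability when the
players share a state in a tensor product of Hilbert spaces and
answer by measuring their own factors. By truncation it suffices to
consider finite dimensional spaces.

Following \cite{KKMTV}, we associate with $G$ a three-player game
$G'$. The referee draws $(x,y)$ as in $G$ and chooses $q\in\{x,y\}$
uniformly. He sends $x$, $y$ and $q$ to the three players in a
uniformly random order. He accepts if the answers to the first two of
these questions are accepted in $G$ and the two players who received
the same question give the same answer.

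\begin{theorem}\label{games}
For every two-player game $G$
$$
\tfrac1{11}\bigl(1-v(G)\bigr)\ \le\ 1-v^*(G')\ \le\ 1-v(G).
$$
\end{theorem}

\noindent{\tt Proof.} The right inequality holds because all three
players can answer according to one optimal classical strategy for
$G$.

Consider a strategy for $G'$ in finite dimensional spaces
$\HH_1,\HH_2,\HH_3$ that is rejected with probability $\varepsilon$.
Put $\HH=\HH_1\oplus\HH_2\oplus\HH_3$. For each question take the
direct sum of the three players' measurements, and average the state
over the permutations of the factors of $\HH^{\otimes3}$. Since $G'$
is symmetric, $\varepsilon$ does not change. The state is now
exchangeable and all players use the same measurements.

Let $\varepsilon_q$ be the probability that two players give
different answers to the question $q$. Then
$$
\tfrac12\,\E(\varepsilon_x+\varepsilon_y)\le\varepsilon .
$$
Also, the answers of the first two players to $(x,y)$ are rejected in
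$G$ with probability at most $\varepsilon$.

Instead of questioning the third player, apply to his system the
measurement of Proposition~\ref{meas}. Its outcome $Z$ is independent
of $(x,y)$. Let $p_q(a|Z)$ be the conditional probability that the
first (equivalently, the second) player answers $a$ to the question
$q$. Apply (\ref{var}) to the function $f$ that maps the answers to
the vectors of an orthonormal basis. We obtain
$$
\E\Bigl[1-\sum_ap_q(a|Z)^2\Bigr]\le5\varepsilon_q .
$$
Let $s_Z(q)$ be an answer maximizing $p_q(\cdot|Z)$. Since
$\max_ap_q(a|Z)\ge\sum_ap_q(a|Z)^2$, a player's answer to $q$ differs
from $s_Z(q)$ with probability at most $5\varepsilon_q$.

The outcome $Z$ and the two answers come from three different
systems, so they have a joint distribution. By the union bound the
pair $(s_Z(x),s_Z(y))$ is rejected in $G$ with probability at most
$$
\varepsilon+5\,\E(\varepsilon_x+\varepsilon_y)\le11\,\varepsilon .
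$$
But $s_Z$ is a classical strategy with shared randomness $Z$. Hence
$1-v(G)\le11\varepsilon$. \qed

With more players no comparison of answers is needed, and the whole
value of the game is nearly preserved. Let $G_k$ be the game with
players $A,B_1,\dots,B_k$ in which the referee plays $G$ with $A$ and
one uniformly chosen $B_j$.

\begin{corollary}\label{many}
Let $d,k\ge2$. If the first player in $G$ has at most $d$ possible
answers, then
$$
0\ \le\ v^*(G_k)-v(G)\ \le\
\frac{\min\bigl\{\,4\sqrt d,\ 115\lceil\ln(dk)\rceil^2\,\bigr\}}{\sqrt k}.
$$
\end{corollary}

\noindent{\tt Proof.} The left inequality is clear. Symmetrize a
strategy over $B_1,\dots,B_k$ as above. Its value is that of a
strategy for $G$ with a $k$-extendible state $\rho$. Each measurement
of $A$ is a channel with $d$-dimensional output. So replacing $\rho$
by the state $\sigma$ of Theorem~\ref{ext} changes the value by at
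most $\frac12\|\rho-\sigma\|_{(d)}$. A strategy with a separable
state is classical. \qed

The PCP theorem \cite{AS,ALMSS} provides $\eta>0$ such that it is
NP-hard to distinguish $v(G)=1$ from $v(G)\le1-\eta$ for explicitly
given two-player games with a bounded number of answers. The game
$G'$ is computed from $G$ in polynomial time, so Theorem~\ref{games}
has the following consequence.

\begin{corollary}\label{NP}
It is NP-hard, under polynomial time reductions, to distinguish
$v^*=1$ from $v^*\le1-\eta/11$ for explicitly given three-player
games with a bounded number of answers.
\end{corollary}

\begin{remark}
Hardness of this kind was the aim of \cite{KKMTV,IV,V}. The proof
above needs no analysis of a linearity or low-degree test against
entangled players. Corollary~\ref{many} gives more. Any hardness of
distinguishing $v(G)\ge c$ from $v(G)\le s$ for games with a bounded
number of answers carries over to the entangled value, with the
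thresholds $c$ and $s+\varepsilon$ for any fixed
$\varepsilon\in(0,c-s)$. The number of players is bounded, and only
two of them are questioned.
\end{remark}

\section{Possible generalizations and open questions}

The logarithmic loss in Theorem~\ref{ext} has two sources. Inequality
(\ref{var}) leads to exponential rather than Gaussian tails, and each
round of localization uses a new block of systems.
\medskip

\noindent\textbf{Question 1.} \textit{Does Theorem~\ref{ext} hold
with the bound $\sqrt{2\ln d/k}$ of \cite{BH}, or with a constant
multiple of it?}
\medskip

By Example~\ref{W} the best constant in (\ref{main-ineq}) lies
between $3/2$ and $2+\sqrt2$.
\medskip

\noindent\textbf{Question 2.} \textit{What is its value?}
\medskip

The iteration in Lemma~\ref{key} uses only the positivity of $\omega$
on products of positive operators. It therefore makes sense for three
commuting von Neumann algebras. Our choice of the initial estimator,
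however, relies on finite dimension, and we have not treated that
case.
\medskip

\noindent\textbf{Question 3.} \textit{Do the results of Section~4
hold, with the same constants, for commuting operator strategies?}

\section{Appendix}

\subsection{The increment of the matrix exponential}

\begin{lemma}\label{exp}
For Hermitian matrices $K$ and $K'$ of the same size
$$
\bigl\|e^{K/2}-e^{K'/2}\bigr\|_2^2\ \le\
\tfrac18\,\|K-K'\|^2\,\Tr\bigl(e^K+e^{K'}\bigr).
$$
\end{lemma}

\noindent{\tt Proof.} For real $x,y$ the convexity of the exponential
gives $|e^{x/2}-e^{y/2}|\le\frac14|x-y|(e^{x/2}+e^{y/2})$, whence
$$
(e^{x/2}-e^{y/2})^2\le\tfrac18(x-y)^2(e^x+e^y).
$$
Let $\{\xi_i\}$ and $\{\zeta_j\}$ be orthonormal eigenbases of $K$
and $K'$, with eigenvalues $x_i$ and $y_j$. Multiply the inequality
for $x_i,y_j$ by $|\langle\xi_i|\zeta_j\rangle|^2$ and sum over
$i,j$. Since
$(x_i-y_j)\langle\xi_i|\zeta_j\rangle=\langle\xi_i|K-K'|\zeta_j\rangle$,
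we get
$$
\bigl\|e^{K/2}-e^{K'/2}\bigr\|_2^2\le
\tfrac18\,\Tr\bigl[(K-K')^2(e^K+e^{K'})\bigr],
$$
which implies the assertion. \qed

\subsection{The choice of a new center}

\begin{lemma}\label{center}
Let $K$ be a random Hermitian $d\times d$ matrix and $w\in(0,1]$ a
random number, both defined on a finite probability space. Put
$u=\sqrt w\,e^{K/2}$, $v=\sqrt w\,e^{-K/2}$ and
$$
\theta=\E\bigl(\|u\|_2^2+\|v\|_2^2\bigr),\qquad
\nu=\E\bigl(\|u-\E u\|_2^2+\|v-\E v\|_2^2\bigr).
$$
There is a nonrandom Hermitian matrix $H$ such that
$$
\E\,w\,\Tr\bigl(e^{K+H}+e^{-K-H}\bigr)\ \le\ 2d+3\sqrt{\theta\nu}.
$$
\end{lemma}

\noindent{\tt Proof.} The matrices $P=\E u^2$ and $R=\E v^2$ are
positive definite. Define $H$ by
$$
e^H=P^{-1/2}(P^{1/2}RP^{1/2})^{1/2}P^{-1/2}.
$$
The Golden--Thompson inequality $\Tr e^{X+Y}\le\Tr e^Xe^Y$ for
Hermitian $X,Y$ \cite[Chapter IX]{Bh} bounds the left-hand side of
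the assertion by
$$
\Tr e^HP+\Tr e^{-H}R=2\,\|P^{1/2}R^{1/2}\|_1 .
$$
Consider the operators $U:\xi\mapsto u\xi$ and $V:\xi\mapsto v\xi$
from $\mathbb C^d$ to the space $L^2$ of random vectors. We have
$U^*U=P$ and $V^*V=R$, so the polar decomposition gives
$\|P^{1/2}R^{1/2}\|_1=\|UV^*\|_1$.

Write $U=U_0+U_1$ and $V=V_0+V_1$, where $U_0$ and $V_0$ correspond
to the constant matrices $\E u$ and $\E v$. Then
$$
\|U\|_2^2+\|V\|_2^2=\theta,\qquad\|U_1\|_2^2+\|V_1\|_2^2=\nu\le\theta .
$$
Since $uv=wI$, we have
$(\E u)(\E v)=(\E w)I-\E[(u-\E u)(v-\E v)]$. Hence
$$
\|U_0V_0^*\|_1=\|(\E u)(\E v)\|_1\le d+\nu/2 .
$$
Finally, $UV^*=U_0V_0^*+U_1V^*+U_0V_1^*$ and $\|U_0\|_2\le\|U\|_2$.
Therefore
$$
\|UV^*\|_1\le d+\nu/2+\|U_1\|_2\|V\|_2+\|U\|_2\|V_1\|_2
\le d+\tfrac32\sqrt{\theta\nu}.
$$
\qed

\end{document}
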